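\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\inc}{inc}
\DeclareMathOperator{\adj}{adj}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{definition*}{Definition}

\begin{document}

\title[Steady Euler flows of prescribed topology]{The sharp H\"older threshold for steady 3d Euler flows of prescribed topology}
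\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $\alpha<\frac13$, we prove that the flow of any smooth solenoidal field on $\TT^3$ is conjugate to the unique most regular flow of a steady Euler solution of class $C^\alpha$. The conjugacy preserves volume, and both it and its inverse are H\"older continuous with any prescribed exponent below $1-2\alpha$, in particular with exponent $\frac13$. The threshold is sharp: we exhibit a smooth field for which no conjugacy with inverse in $C^{1/3}$ exists when $\alpha>\frac13$. The solutions can be made to violate Bernoulli's law, which also gives the stationary version of Onsager's conjecture. The proof uses a local, topology-preserving convex integration scheme in which the Reynolds stress is moved along the stream lines into disjoint slabs.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

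\section{Introduction}

The stationary Euler equations
\begin{equation}\label{E.Euler}
\Div(v\otimes v)+\nabla p=0\,,\qquad \Div v=0
\end{equation}
describe the equilibria of an ideal fluid and of a perfectly conducting plasma. A basic question, which goes back to Arnold and Moffatt \cite{AK,Mo}, is whether the stream lines of a solution on $\TT^3=(\RR/\mathbb Z)^3$ can have the topology of an arbitrary solenoidal field~$v_0$.

For smooth solutions and smooth conjugacies the answer is negative \cite{CV,EP}. Weak solutions are much more flexible. Bounded ones satisfy an h-principle, by work of Choffrut and Sz\'ekelyhidi \cite{CS}. More recently, Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas \cite{EPP} proved that the flow of any smooth $v_0$ is conjugate to a flow of a steady solution of class $C^\alpha$. Their conjugacy and its inverse are of class $C^\beta$, for any given $\beta\in(\sqrt{2/3},1)$. The exponent $\alpha$ is not specified, but the proof requires $\alpha\le(1-\beta)/15360$.

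The purpose of this paper is to find the exponent at which flexibility turns into rigidity. It is Onsager's exponent~$\frac13$.

\subsection{Main results}

A \emph{steady Euler flow} will be a continuous field $v$ that solves \eqref{E.Euler} in the sense of distributions for some~$p$. It satisfies \emph{Bernoulli's law} if
\begin{equation}\label{E.Bernoulli}
\Div(Bv)=0\,,\qquad B:=p+\tfrac12|v|^2\,.
\end{equation}
This is the local energy balance of a stationary solution. A H\"older field can have several flows, and we will single one out by its regularity.

\begin{definition*}
A \emph{flow} of $v$ is a continuous one-parameter group $X_t$ of volume-preserving homeomorphisms of $\TT^3$ with $\partial_tX_t=v\circ X_t$. It is \emph{$\sigma$-regular} if the functions $g$ for which $g\circ X_t$ is bounded in $C^\sigma(\TT^3)$, locally uniformly in~$t$, separate the points of~$\TT^3$.
\end{definition*}

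A flow of class $L^\infty_{\rm loc}(\RR,C^\sigma)$ is $\sigma$-regular. So is a flow of the form $\Phi\circ X_t^0\circ\Phi^{-1}$ with $X^0_t$ smooth and $\Phi^{-1}\in C^\sigma$.

\begin{theorem}\label{T.main}
Let $v_0\in C^\infty(\TT^3,\RR^3)$ be solenoidal, with flow $X^0_t$. Let $\varepsilon_0>0$ and
\[
0<\alpha<\frac13\,,\qquad \frac{1-\alpha}2<\beta<1-2\alpha\,,\qquad 0<\beta'<\frac1{1+2\alpha}\,.
\]
Then there are a steady Euler flow $v\in C^\alpha(\TT^3,\RR^3)$, smooth volume-preserving diffeomorphisms $\Phi_q$ and a volume-preserving homeomorphism $\Phi$ of $\TT^3$ such that:
\begin{enumerate}
\item $\Phi_q\to\Phi$ in $C^{\beta'}$ and $\Phi_q^{-1}\to\Phi^{-1}$ in $C^\beta$.
\item $(\Phi_q)_*v_0\to v$ in $C^\alpha$.
\item $\|v-v_0\|_{H^{-1}}+\|\Phi-\id\|_{C^0}<\varepsilon_0$.
\item $X_t:=\Phi\circ X_t^0\circ\Phi^{-1}$ is the only $\beta$-regular flow of $v$. In fact, every $\sigma$-regular flow of $v$ with $\sigma>1-\alpha-\beta$ equals $X_t$.
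\item $C^{-1}|v_0|\le|v|\le C|v_0|$ for some $C$, and $\Phi$ fixes the zeros of $v_0$.
\item If $v_0\cdot\nabla|v_0|^2\not\equiv0$, then $v$ does not satisfy Bernoulli's law.
\end{enumerate}
\end{theorem}

The second result shows that the range of $\alpha$ cannot be extended past $\frac13$.

\begin{theorem}\label{T.rigid}
There is a solenoidal field $v_0\in C^\infty(\TT^3,\RR^3)$, with flow $X^0_t$, that has the following property. Let $v\in C^\alpha$ be a steady Euler flow with $\frac13<\alpha<1$, and let $\Phi$ be a homeomorphism of $\TT^3$. Assume that one of these conditions holds:
\begin{enumerate}
\item $\Phi^{-1}\in C^\beta$ for some $\beta\in[0,1)$ with $\beta>1-2\alpha$. This is automatic if $\alpha>\frac12$.
\item The integral curves of $v$ are unique.
\end{enumerate}
Then $\Phi\circ X^0_t\circ\Phi^{-1}$ is not a flow of $v$.
\end{theorem}

\begin{corollary}
Let $\alpha\in(0,1)$, $\alpha\ne\frac13$. The following statement is true if and only if $\alpha<\frac13$: every smooth volume-preserving flow on $\TT^3$ is conjugate to a flow of a steady Euler flow of class $C^\alpha$, by a homeomorphism $\Phi$ with $\Phi,\Phi^{-1}\in C^{1/3}$.
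\end{corollary}

Let us comment on these results. First, Theorem~\ref{T.main} contains \cite[Theorem~1.1]{EPP}. For a given $\beta\in(\sqrt{2/3},1)$, it yields that statement with any $\alpha<(1-\beta)/2$ and with uniqueness in a larger class of flows.

Second, Bernoulli's law holds for $\alpha>\frac13$ by the argument of Constantin, E and Titi \cite{CET}. Item (vi) is therefore the flexible half of Onsager's conjecture for steady flows in three dimensions.

Third, by (v) the theorem applies to compactly supported fields on $\RR^3$. For example, any smoothly embedded solid torus supports $C^\alpha$ equilibria with nested invariant tori, for all $\alpha<\frac13$. Smooth nonsymmetric equilibria with nested tori have recently been found in particular domains \cite{GLT}.

Some questions remain open. We do not treat the endpoint $\alpha=\frac13$, conjugacies with $\beta\ge1-2\alpha$ when $\alpha<\frac13$, or general conjugacies with $\beta\le 1-2\alpha$ when $\frac13<\alpha\le\frac12$. As in \cite{EPP}, we do not claim that the individual integral curves of the field in Theorem~\ref{T.main} are unique.

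\subsection{Strategy of the proof and relation to earlier schemes}

Convex integration was brought to the Euler equations by De Lellis and Sz\'ekelyhidi (see \cite{DS}). For time-dependent solutions, the exponent $\frac13$ was reached by Isett \cite{Isett} in three dimensions and by Giri and Radu \cite{GR} in two. The steady problem in three dimensions resembles the latter case, with the stream lines playing the role of time. Waves must be transported by $v$, so they cannot be placed on disjoint pipes. Giri and Radu separate them in time instead, at the price of an auxiliary slow perturbation.

The idea of perturbing a field by pushing it forward is due to \cite{EPP}, from which we also take the initial Reynolds stress. It was applied to ideal MHD in \cite{EPP2}. Giardi and Sz\'ekelyhidi \cite{GS1,GS2} combined it with separation in time, and reached the exponents $\frac15$ and then $\frac13$ for time-dependent MHD. We use several of their ideas. The diffeomorphisms are time-one maps of solenoidal fields, their action is expanded in Lie--Taylor series, the slow displacement solves a second-order equation, and maps built from mollified data are applied to the unmollified field. The solutions in \cite{GS1,GS2} are not steady, and their magnetic field has no zeros.

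In our problem there is no global time function, the stream lines may be recurrent, and $v_0$ may vanish to any order on a complicated set. We deal with this by a construction that is local and invariant under scaling by $|v_0|$, and that never solves the linearized Euler equations. In each flow box we move the stress to thin slabs by matching two moments along each stream line. The slow displacement is then given by an explicit linear operator. Its errors are absorbed by a finite iteration in the spirit of K\"all\'en \cite{Ka}. The oscillatory displacement is Hamiltonian on a family of surfaces, which makes its effect on $v$ almost explicit.

Theorem~\ref{T.rigid} combines Anosov's ergodic flows \cite{An}, the commutator estimate of \cite{CET}, and the identity behind the Liouville theorem for Beltrami fields \cite{Na,CC}.

Section~\ref{S.overview} states the inductive hypotheses and three propositions. The perturbation is constructed and estimated in Sections~\ref{S.boxes}--\ref{S.fast}. Section~\ref{S.step} closes the induction and Section~\ref{S.initial} starts it. The two theorems are proved in Sections~\ref{S.proof} and~\ref{S.rigid}. An appendix contains the estimates for compositions and for the divergence equation.

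\section{Overview of the convex integration scheme}\label{S.overview}

We first explain the exponents, ignoring small losses. Suppose that $|v|\sim1$, that $|\nabla v|\le\omega$, and that the Reynolds stress has size $a^2$. Suppose also that the stress varies over lengths $a/\omega$ across the stream lines and over times $1/\omega$ along them. We cancel it with shears of amplitude $a$ and wavelength $a/(\lambda\omega)$. The new amplitude is $a\lambda^{-1/2}$ and the new gradient is $\lambda\omega$, so $a\sim(a/\omega)^{1/3}$ along the iteration. Each step moves points by $a/\omega$ and distorts lengths by $\lambda$, so the accumulated distortion is $a^{-2}$. This accounts for the bounds on $\beta$ and $\beta'$.

\subsection{Weighted norms}

We may assume that $v_0\not\equiv0$ and, after multiplying by a constant, that $|v_0|\le1$ and $|\nabla v_0|\le1$. Set
\[
r:=|v_0|\,,\qquad \Omega:=\{r>0\}\,.
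\]
The function $r$ is $1$-Lipschitz. Let $\cT^m$ be the space of smooth functions or tensors on $\Omega$ with $|\nabla^kf|\le C_kr^{m-k}$ for all $k\geq 0$. Then $r,v_0\in\cT^1$. For $m\ge1$, the elements of $\cT^m$ extend by zero to Lipschitz functions on~$\TT^3$.

We write $e^{t\xi}$ for the flow of $\xi$. A \emph{tame diffeomorphism} is a finite composition of maps $e^\xi$ with $\xi=\curl\psi$ and $\psi\in\cT^2$. Such a map $\phi$ is a bi-Lipschitz, volume-preserving homeomorphism of $\TT^3$. It fixes $\TT^3\setminus\Omega$ and changes $r$ by a bounded factor. Rescaling lengths by $r$, one sees that $\phi^{\pm1}-\id\in\cT^1$ and that $\phi_*$ preserves each $\cT^m$.

For symmetric matrix fields we write $T\equiv T'$ if $\Div(T-T')=\nabla\pi$ with $\pi\in\cT^2$. We also set $v\odot w:=v\otimes w+w\otimes v$.

\begin{definition}
A \emph{subsolution} is a pair $(v,R)$, with $v\in\cT^1$ solenoidal and $R\in\cT^2$ symmetric, such that $v\otimes v\equiv R$.
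\end{definition}

These equations then hold on all of $\TT^3$ in the sense of distributions. The operations used below are local, and they are uniform after rescaling lengths by $r$. Consequently, every object that we construct and estimate by a multiple of $r^m$ belongs to $\cT^m$. We will not repeat this qualitative fact.

Quantitative bounds refer to a triple of \emph{scales} $(v,\ell,\tau)$. With $D:=v\cdot\nabla$, we call
\[
\ell r\,\partial_1\,,\quad \ell r\,\partial_2\,,\quad \ell r\,\partial_3\,,\quad \tau D
\]
the \emph{letters}, and their compositions the \emph{words}. We denote by $\|f\|_n$ the maximum of $\sup_\Omega|Wf|$ over the words $W$ of length at most $n$, including the empty one. For a weight $A=cr^m$, we write
\[
f=O_n(A)\qquad\text{if}\qquad \|f/A\|_n\le C\,.
\]
Constants may depend on $v_0$, on $n$, on the number $\delta$ fixed below and on the constants in the hypotheses. They do not depend on the other parameters, or on the $\cT^m$ bounds of $v$ and $R$. The scales will satisfy
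\begin{equation}\label{E.H}
\Div v=0\,,\quad C^{-1}r\le|v|\le Cr\,,\quad \nabla v=O_n(\omega)\,,\quad \ell\le\tau\le\omega^{-1}\le1\,,
\end{equation}
with $v\in\cT^1$. Induction on the length of the words then gives $v=O_{n+1}(r)$ and $\nabla^kr=O_{n+1}(r^{1-k})$. Hence, up to order $n+1$, the bound $f=O_k(A)$ just means that $|Wf|\le CA$ for words of length at most $k$. These bounds multiply. Applying $\nabla$ or $D$ costs one order and a factor $(\ell r)^{-1}$ or $\tau^{-1}$, respectively.

\subsection{Inductive hypotheses}

Fix $\delta\in(0,\frac14]$. Given $a\in(0,1)$ and $\omega\ge1$, put
\begin{equation}\label{E.param}
a_+:=a^{1+\delta},\quad \epsilon:=a^{\delta^2/5},\quad \lambda:=a^{-2\delta}\epsilon^{-3},\quad \omega_+:=\Big(\frac a{a_+}\Big)^{2+\delta}\omega=\frac{\lambda\omega}{\epsilon^2}\,.
\end{equation}
Then $\epsilon^{-1}\le\lambda\le a^{-1}$ and $a^3\le\epsilon a_+^2=a^2/(\epsilon^2\lambda)$. We say that a subsolution has \emph{level} $(a,\omega)$ and \emph{order} $N$ if
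\begin{equation}\label{E.ind}
\|\nabla v\|_N\le\omega\,,\qquad \|R/r^2\|_N\le a^2\qquad\text{at the scales }(v,a/\omega,1/\omega)\,.
\end{equation}
This property persists when $\omega$ is increased.

\begin{proposition}\label{P.step}
Given $\delta$ and $C_1\geq1$, there are $N$, $a_*>0$ and $C$ such that the following holds. Let $(v,R)$ be a subsolution of level $(a,\omega)$ and order $N$, with $a\le a_*$, $\omega\geq1$ and $C_1^{-1}r\le|v|\le C_1r$. Then there are a tame diffeomorphism $\phi$ and a subsolution $(\phi_*v,R_+)$ of level $(a_+,\omega_+)$ and order $N$, with
\[
|\phi_*v-v|\le Car\,,\qquad |\phi^{\pm1}-\id|\le a/\omega\,,\qquad |\nabla\phi^{\pm1}|\le(a/a_+)^{2+\delta}\,.
\]
\end{proposition}

We will deduce this from a version that loses a fixed number of derivatives. In it, $(v,R)$ need not be a subsolution.

\begin{proposition}\label{P.pert}
There is $L=L(\delta)$ such that the following holds for each $n\ge1$. Suppose that, at the scales $(v,a/\omega,1/\omega)$, \eqref{E.H} holds to order $n+L$ and $R\in\cT^2$ is symmetric with $R=O_{n+L}(a^2r^2)$. Let $O^+$ refer to the scales $(v,a/(\lambda\omega),1/(\lambda\omega))$. If $a$ is small enough, independently of $\omega$, there is a tame diffeomorphism $\phi$ such that:
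\begin{enumerate}
\item $\phi_*v=v+O_n^+(ar)$ and $\phi_*v\otimes\phi_*v\equiv v\otimes v-R+O^+_n(\epsilon a_+^2r^2)$.
\item $|\phi^{\pm1}-\id|\le Car/\omega$ and $|\nabla\phi^{\pm1}|\le C\lambda$.
\item $\phi_*u=O_n^+(\lambda^2r)$ for every vector field $u=O_n(r)$.
\end{enumerate}
\end{proposition}

The iteration starts from one of the following subsolutions.

\begin{proposition}\label{P.initial}
There are a constant $C_0\geq2$, tame diffeomorphisms $\phi^k$ and symmetric $R^k\in\cT^2$ such that $v^k:=\phi^k_*v_0$ satisfies
\[
\Div(v^k\otimes v^k)-\nabla r^2=\Div R^k\,,\qquad \tfrac12r\le|v^k|\le C_0r\,.
\]
As $k\to\infty$, we have $\sup_\Omega|R^k|/r^2+\|\phi^k-\id\|_{C^0}+\|v^k-v_0\|_{H^{-1}}\to0$, and $|v^k|^2v^k\to3r^2v_0$ in the sense of distributions.
\end{proposition}

\subsection{Two identities}

We regard vector potentials as $1$-forms, so that $\cL_v\psi=D\psi+(\nabla v)^T\psi$, and stresses as contravariant tensors. With this convention, curl commutes with volume-preserving pushforwards, and $[v,\curl\psi]=\curl\cL_v\psi$ for solenoidal $v$. For $\xi=\curl\psi$ we have $\frac d{dt}e^{t\xi}_*v=e^{t\xi}_*[v,\xi]$, and therefore
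\begin{equation}\label{E.push}
e^\xi_*v=v+\curl\Theta\,,\qquad \Theta:=\int_0^1e^{t\xi}_*\cL_v\psi\,dt\,.
\end{equation}
For a symmetric matrix field $M$, let $(\inc M)_{ij}:=\varepsilon_{ikl}\varepsilon_{jmn}\partial_k\partial_mM_{ln}$. This matrix is symmetric and
\begin{equation}\label{E.inc}
\Div\inc M=0\,.
\end{equation}
If $M=f(\theta)\,\nabla\vartheta\otimes\nabla\vartheta$, the term of $\inc M$ in which both derivatives fall on $f$ is $f''(\theta)\,\zeta\otimes\zeta$, with $\zeta=\nabla\theta\times\nabla\vartheta$.

\smallskip
\noindent\emph{Convention.} In Sections~\ref{S.boxes}--\ref{S.fast} and in Lemma~\ref{L.div} we usually omit the order. A statement written with $O(\cdot)$ means that the conclusions hold to order $n$ if the hypotheses hold to order $n+L'$, with $L'$ independent of $n$. The proof of Proposition~\ref{P.pert} chains together a number of such statements that depends only on $\delta$. This defines $L$.

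\section{Construction of the flow boxes and the slabs}\label{S.boxes}

\subsection{Flow boxes}\label{SS.boxes}

In this subsection and the next we only assume that $v\in\cT^1$, $C^{-1}r\le|v|\le Cr$ and $|\nabla v|\le C\omega$ with $\omega\ge1$, and that
\[
\nu:=\omega(\ell+\tau)^2/\tau
\]
is small. We allow $\ell>\tau$, as this is needed in Section~\ref{S.initial}.

Given $x\in\Omega$, let $\rho:=|v(x)|$ and complete $e_0:=v(x)/\rho$ to a positive orthonormal basis $e_0,e_1,e_2$. Consider the map
\[
P=(P_0,P_1,P_2)\mapsto e^{P_0v/\rho}(x+P_1e_1+P_2e_2)
\]
on the cylinder $|s|,|z|<100$, where
\[
s:=\frac{P_0}{\tau\rho}\,,\qquad z:=\frac{(P_1,P_2)}{\ell\rho}\,.
\]
Its image lies within distance $C(\ell+\tau)\rho$ of $x$, where $r$ is comparable to $\rho$. By Gr\"onwall's inequality, its differential is within $C\omega(\ell+\tau)\le C\nu$ of the matrix $(e_0,e_1,e_2)$. It is thus an embedding, and we regard $P$, $s$ and $z$ as coordinates. They satisfy $\tau Ds=1$ and $Dz=0$. Put $Q_k(x):=\{|s|<k,\ |z|<k\}$.

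Suppose that $Q_5(x)$ meets $Q_5(x')$. Then $|v(x)-v(x')|\le C\omega(\ell+\tau)\rho$. The change of coordinates has $\partial_{s'}=\partial_s$ and
\[
|\partial s/\partial z'|\le C\omega(\ell+\tau)\ell/\tau\le C\nu\,,
\]
and $\partial z/\partial z'$ is within $C\nu$ of a constant orthogonal matrix $\mathsf O$. Integrating along segments, we find that $Q_5(x')\subset Q_{16}(x)$ and that, for some constants $s_0,z_0$,
\begin{equation}\label{E.trans}
|s-s'-s_0|+|z-\mathsf Oz'-z_0|\le C\nu\qquad\text{on }Q_5(x')\,.
\end{equation}

Choose a maximal family of points $x_j$ for which the sets $Q_{1/4}(x_j)$ are disjoint, and let $Q_j:=Q_5(x_j)$. By \eqref{E.trans} and maximality, the sets $Q_1(x_j)$ cover $\Omega$. Comparing volumes, each $Q_j$ meets at most $N_0$ of the boxes $Q_{j'}$, where $N_0$ is an absolute constant. Fix an even function $\kappa\in C_c^\infty((-2,2),[0,1])$ equal to $1$ on $[-1,1]$, and define the partition of unity
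\[
\chi_j:=\frac{\kappa(s_j)\kappa(|z_j|)^2}{\Sigma}\,,\qquad \Sigma:=\sum_{j}\kappa(s_j)\kappa(|z_j|)^2\in[1,N_0]\,.
\]
We drop the index $j$ from $\rho$ and from the coordinates when working in one box.

\subsection{Slabs}\label{SS.slabs}

Let $d:=1/(100N_0)$. For each index $I=(j,i,\pm)$ with $1\le i\le6$, we choose $s_I\in\pm[3,4]$ so that the slabs
\[
U_I:=\{|s-s_I|<d,\ |z|<3\}\subset Q_j
\]
are pairwise disjoint. This can be done one index at a time. Indeed, at most $12N_0$ of the earlier slabs meet $Q_j$. By \eqref{E.trans}, each of them lies in a set $\{|s-c|<2d\}$, so it excludes an interval of length $6d$ for $s_I$. The total excluded length is at most $72N_0d<1$.

Fix an even $h\in C_c^\infty(-d,d)$ with $\int(h')^2=1$. On $Q_j$, put $h_I:=h(s-s_I)$ and $g_I:=h'(s-s_I)$. Then $\int g_I^2\,ds=1$ and $\int sg_I^2\,ds=s_I$. Fix $(j,i)$ and abbreviate the two corresponding indices by $\pm$. For a function $f$ on $Q_j$, define
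\[
c_\pm[f](z):=\int_{-2}^2\chi_jf\,\frac{s-s_\mp}{s_\pm-s_\mp}\,ds\,.
\]
For each $z$, the function $\chi_jf-c_+[f]g_+^2-c_-[f]g_-^2$ is orthogonal to $1$ and $s$. Integrating twice in $s$, we obtain
\begin{equation}\label{E.moment}
\chi_jf-c_+[f]g_+^2-c_-[f]g_-^2=\partial_s^2G_{ji}[f]\,,
\end{equation}
where $G_{ji}[f]$ is linear in $f$ and compactly supported in $Q_j$. Moreover,
\begin{equation}\label{E.root}
c_\pm[f]=\kappa(|z|)^2\int_{-2}^2\frac{\kappa(s)f}{\Sigma}\,\frac{s-s_\mp}{s_\pm-s_\mp}\,ds\,,
\end{equation}
and the last fraction is at least $\frac18$. Hence $c_\pm[f]$ has a smooth square root when $f$ is positive.

\subsection{Decomposition of a stress}

From here to the end of Section~\ref{S.fast} we work under the hypotheses of Proposition~\ref{P.pert}, at the scales $(v,\ell,\tau)$ with
\[
\ell:=a/\omega\,,\qquad \tau:=\epsilon/\omega\,.
\]
The hypotheses remain true at these scales, and $\nu\le4\epsilon$. We set $\Lambda:=1+\log(1/a)$. For small $a$, any fixed power of $\Lambda$ is smaller than $\epsilon^{-1/2}$.

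\begin{lemma}\label{L.chart}
On $Q_j$ we have $\nabla P=O(1)$. A function is $O_n(1)$ on $Q_j$ if and only if it is bounded in $C^n$ as a function of $(s,z)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{L.compare}, on $Q_j$ we may replace the letters $\ell r\partial_i$ by $\ell\rho\partial_i$. Let $M:=(\nabla P)^{-1}$, with columns $M_0,M_1,M_2$. Then
\[
\partial_s=\tau D\,,\qquad \partial_{z_i}=\ell\rho\,M_i\cdot\nabla\,,\qquad \partial_sM=\tau(\nabla v)M\,,\qquad M|_{s=0}=(v/\rho,e_1,e_2)\,.
\]
The initial datum has bounded $z$-derivatives. Suppose that $M$ is bounded in $C^k(s,z)$, as is the case for $k=0$. By Lemma~\ref{L.compare}, every function that is $O_{k+1}(1)$ is bounded in $C^{k+1}(s,z)$. This applies to $\tau\nabla v$, so the linear equation bounds $M$ in $C^{k+1}(s,z)$. By induction we get one implication, as well as bounds for $\nabla P=M^{-1}$ in these coordinates. The converse follows from Lemma~\ref{L.compare} and
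\[
\ell\rho\,\partial_i=(\ell/\tau)\,\partial_iP_0\,\partial_s+\partial_iP_1\,\partial_{z_1}+\partial_iP_2\,\partial_{z_2}\,.\qedhere
\]
\end{proof}

In particular, $\Sigma$ and $\chi_j$ are $O(1)$. Let $u_1,\dots,u_6$ be the vectors $(1,\pm1,0)$, $(1,0,\pm1)$, $(0,1,\pm1)$ divided by $\sqrt2$. The matrices $u_i\otimes u_i$ form a basis of the symmetric matrices, and their sum is $2\,\Id$. Choose orthonormal vectors $k_i,k_i'$ with $k_i\perp(1,0,0)$ and $k_i\times k_i'=u_i$. For $I=(j,i,\pm)$, define on $Q_j$
\[
\theta_I:=k_i\cdot P\,,\qquad \vartheta_I:=k_i'\cdot P\,,\qquad \zeta_I=\zeta_{ji}:=\nabla\theta_I\times\nabla\vartheta_I\,.
\]
Here $D\theta_I=0$ and $D\vartheta_I$ is constant, so $[v,\zeta_I]=0$.

The components of $\zeta_{ji}$ in the basis $e_0,e_1,e_2$ are within $C\nu$ of $u_i$. Thus any symmetric matrix field can be written on $Q_j$ as $S=\sum_iS_{ji}\,\zeta_{ji}\otimes\zeta_{ji}$. The functions $S_{ji}$ are linear in $S$ with coefficients $O(1)$, and they are close to $\frac12$ when $S$ is close to $\Id$. Define the linear operators
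\[
\cA S:=\sum_Ic_I[S_{ji}]\,g_I^2\,\zeta_I\otimes\zeta_I\,,\qquad \mathcal HS:=\tau^2\sum_{j,i}G_{ji}[S_{ji}]\,\zeta_{ji}\otimes\zeta_{ji}\,.
\]
By \eqref{E.moment} and Lemma~\ref{L.chart}, for $S=O(a^2r^2)$ we have
\begin{equation}\label{E.AH}
S-\cA S=\cL_v^2\,\mathcal HS\,,\qquad \cA S=O(a^2r^2)\,,\qquad \mathcal HS=O(\tau^2a^2r^2)\,.
\end{equation}

\section{Estimates on the slow diffeomorphism}\label{S.slow}

The first diffeomorphism replaces the stress by a sum of rank-one matrices with disjoint supports, up to a negligible error. It introduces no new scales.

\begin{lemma}\label{L.slow}
There are a tame diffeomorphism $\phi^{\rm s}=e^\xi$ with $\xi=O(\ell r)$, and functions $\gamma_I=\gamma_I(z)=O(ar)$ on $Q_j$, vanishing for $|z|\ge2$, such that $\tilde v:=\phi^{\rm s}_*v=v+O(ar)$ and
\begin{equation}\label{E.slow}
\tilde v\otimes\tilde v+\phi^{\rm s}_*\sum_Ig_I^2\gamma_I^2\,\zeta_I\otimes\zeta_I\equiv v\otimes v-R+O(a^3r^2)\,.
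\end{equation}
\end{lemma}

\begin{proof}
Let $S=O(a^2r^2)$ be a symmetric matrix field, to be chosen later. Apply Lemma~\ref{L.div}(ii) to $H:=\mathcal HS$. This gives a potential $\psi$, linear in $S$. Since $\tau a=\epsilon\ell$,
\[
\xi:=\curl\psi=O(\Lambda\epsilon^2\ell r)\,,\qquad \Theta_0:=\cL_v\psi=O(\Lambda\tau a^2r^2)\,.
\]
We have $\cL_v^2H-D^2H=O(\omega\tau a^2r^2)$ and $\omega\tau=\epsilon$. So that lemma and \eqref{E.AH} give
\[
v\odot\curl\Theta_0\equiv S-\cA S+\mathcal E_0S\,,\qquad \mathcal E_0S=O(\Lambda^2\epsilon a^2r^2)\,,
\]
with $\mathcal E_0$ linear. By \eqref{E.push} and Lemma~\ref{L.compose}(i), $\tilde v:=e^\xi_*v=v+w$, where
\[
w=\curl\Theta=O(\Lambda\epsilon ar)\,,\qquad \Theta=\int_0^1e^{t\xi}_*\Theta_0\,dt\,.
\]
With the operator $\mathcal R$ of Lemma~\ref{L.div}(i), we obtain
\begin{gather}
\tilde v\otimes\tilde v+e^\xi_*\cA S\equiv v\otimes v+S+\mathcal E(S)\,,\label{E.ES}\\
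\mathcal E(S):=\mathcal E_0S+\mathcal R(\Theta-\Theta_0)+w\otimes w+(e^\xi_*\cA S-\cA S)\,.\nonumber
\end{gather}

Fix $n_0=n_0(\delta)$ with $\epsilon^{n_0/2}\le a$. Expand each pushforward in $\mathcal E(S)$ as
\[
e^{t\xi}_*T=\sum_{k<n_0}\frac{(-t\cL_\xi)^kT}{k!}+\int_0^t\frac{(t-t')^{n_0-1}}{(n_0-1)!}\,e^{t'\xi}_*(-\cL_\xi)^{n_0}T\,dt'\,.
\]
Each $\cL_\xi$ is linear in $S$ and gains a factor $\Lambda\epsilon^2$. By Lemma~\ref{L.compose}(i), the integral remainders contribute $O(a^3r^2)$. Hence
\[
\mathcal E(S)=\mathcal P(S)+O(a^3r^2)\,,
\]
where $\mathcal P(S)$ is a finite sum of multilinear operators of positive degree evaluated at $(S,\dots,S)$. Suppose that all the arguments of these operators are $O(a^2r^2)$. Those that come from the four terms of $\mathcal E$ are then bounded by $a^2r^2$ times $\Lambda^2\epsilon$, $\Lambda^3\epsilon^2$, $\Lambda^2\epsilon^2$ and $\Lambda\epsilon^2$, respectively. Thus $\mathcal P(S)=O(\epsilon^{1/2}a^2r^2)$. By multilinearity, for $S,S'=O(a^2r^2)$ and any $c>0$,
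\[
S-S'=O(ca^2r^2)\quad\Longrightarrow\quad \mathcal P(S)-\mathcal P(S')=O(\epsilon^{1/2}ca^2r^2)\,.
\]

Put $S_0:=C_2a^2r^2\,\Id-R$, where $C_2$ is a large constant, and $S_{k+1}:=S_0-\mathcal P(S_k)$. By induction, $S_{k+1}-S_k=O(\epsilon^{(k+1)/2}a^2r^2)$ for $k\le n_0$. We choose $S:=S_{n_0}$. Then
\[
S+\mathcal E(S)=S_0+O(a^3r^2)\equiv-R+O(a^3r^2)\,.
\]
The matrix $S/(C_2a^2r^2)$ is close to $\Id$, so $S_{ji}\ge\frac14C_2a^2r^2$. By \eqref{E.root} and Lemma~\ref{L.chart}, $\gamma_I:=c_I[S_{ji}]^{1/2}$ is smooth and $O(ar)$. Now \eqref{E.ES} is \eqref{E.slow}.
\end{proof}

\section{Estimates on the oscillatory diffeomorphism}\label{S.fast}

By Lemma~\ref{L.compare}, replacing $v$ by $\tilde v$ does not change the classes $O(\cdot)$. The field $\tilde v$ also satisfies \eqref{E.H}. We push forward by $\phi^{\rm s}$ the boxes, the slabs, the coordinates and all the functions of the coordinates, and we keep their names. In this section, $D:=\tilde v\cdot\nabla$.

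The slabs are still disjoint, and $\tau Ds=1$, $Dz=0$. Lemma~\ref{L.chart} still holds, by Lemma~\ref{L.compose}(i). Since $\phi^{\rm s}$ preserves volume, the pushforward of $\zeta_I$ is again $\nabla\theta_I\times\nabla\vartheta_I$. So the second term in \eqref{E.slow} is now
\[
T:=\sum_Ig_I^2\gamma_I^2\,\zeta_I\otimes\zeta_I\,.
\]
Let $O^*$ refer to the scales $(\tilde v,\ell/\lambda,\tau)$.

\subsection{Definition of the diffeomorphism}

We work in one slab and omit the index $I$. Define
\begin{equation}\label{E.wave}
\varphi:=\frac{\lambda\theta}{\ell\rho}\,,\qquad F:=\sqrt2\,\frac{\ell\rho}\lambda\,\gamma\sin\varphi\,,\qquad \psi:=\tau hF\,\nabla\vartheta\,.
\end{equation}
The functions $\varphi$ and $F$ depend only on $z$, and $\psi$ is compactly supported in the slab. Let $\phi^{\rm f}$ be the tame diffeomorphism that equals $e^\xi$ in each slab, where
\[
\xi:=\curl\psi=\tau\nabla(hF)\times\nabla\vartheta\,,
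\]
and is the identity elsewhere.

Complete $\varphi/\lambda$ to orthonormal linear coordinates $(\varphi/\lambda,z^\perp)$ of the $z$-plane. Let $O^\sharp$ refer to bounds on derivatives in the coordinates $(s,\varphi,z^\perp)$. By Lemmas~\ref{L.chart} and~\ref{L.compare},
\[
O_n(A)\subset O_n^\sharp(A)\subset O_n^*(A)\,.
\]
Since $a\tau\le\ell$,
\[
\xi=O(\ell r)\,\zeta\cos\varphi+O(\ell r/\lambda)\sin\varphi\,,
\]
where the first coefficient is a scalar. The gradients of $s$, $z^\perp$ and $\varphi/\lambda$ are $O((\ell r)^{-1})$, and $\zeta\cdot\nabla\varphi=0$. Hence the three components of $\xi$ in the coordinates $(s,\varphi,z^\perp)$ are $O^\sharp(1)$. It follows that composition with $e^{t\xi}$, $|t|\le1$, preserves $O_n^\sharp(A)$. In particular, on all of $\Omega$,
\begin{equation}\label{E.fastcomp}
(\phi^{\rm f})^{\pm1}-\id=O^*(\ell r)\,,\qquad f=O_n(A)\ \Longrightarrow\ f\circ(\phi^{\rm f})^{-1}=O_n^*(A)\,.
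\end{equation}

\subsection{The new velocity field}

We have $\cL_{\tilde v}\psi=gF\nabla\vartheta$ and $\xi\cdot\nabla\vartheta=0$. So \eqref{E.push} gives
\begin{equation}\label{E.w}
w:=\phi^{\rm f}_*\tilde v-\tilde v=\curl(\bar F\nabla\vartheta)\,,\qquad \bar F:=\int_0^1(gF)\circ e^{-t\xi}\,dt\,.
\end{equation}
Since $h$ and $g=h'$ depend only on $s$,
\begin{equation}\label{E.bracket}
\xi\cdot\nabla(gF)=(hg'-g^2)\,F\,\frac{(\nabla F\times\nabla\vartheta)\cdot\nabla P_0}\rho\,.
\end{equation}
Now $F=O^\sharp(a\ell r^2/\lambda)$ and $\nabla F=O^\sharp(ar)$. Therefore
\[
\bar F-gF=-\int_0^1(1-t)\,[\xi\cdot\nabla(gF)]\circ e^{-t\xi}\,dt=O^*(a^2\ell r^2/\lambda)\,.
\]
The gradient of this difference is $O^*(a^2r)$. As $a\le1/\lambda$, we conclude that
\begin{equation}\label{E.wmain}
w=\sqrt2\,g\gamma\,\zeta\cos\varphi+O^*(ar/\lambda)\,,\qquad \bar F\nabla\vartheta=O^*(a\ell r^2/\lambda)\,.
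\end{equation}

\subsection{The new Reynolds stress}

By \eqref{E.wmain}, in each slab
\begin{equation}\label{E.osc}
w\otimes w=g^2\gamma^2\zeta\otimes\zeta-\inc\Big(\frac{\ell^2\rho^2}{4\lambda^2}\,g^2\gamma^2\cos(2\varphi)\,\nabla\vartheta\otimes\nabla\vartheta\Big)+O^*\Big(\frac{a^2r^2}\lambda\Big)\,.
\end{equation}
All the terms are compactly supported in the slab. Thus \eqref{E.inc} gives $w\otimes w\equiv T+O^*(a^2r^2/\lambda)$. Next we apply Lemma~\ref{L.div}(i) at the scales $(\tilde v,\ell/\lambda,\tau)$, where the logarithmic factor is at most $2\Lambda$. Since $\ell/\tau=a/\epsilon$, it gives
\[
\tilde v\odot w\equiv O^*\big(\Lambda a^2r^2/(\epsilon\lambda)\big)\,.
\]
Let $\phi:=\phi^{\rm f}\circ\phi^{\rm s}$, so that $\phi_*v=\tilde v+w=v+O^*(ar)$. Adding these estimates to \eqref{E.slow} and using \eqref{E.param},
\[
\phi_*v\otimes\phi_*v\equiv v\otimes v-R+O^*(\epsilon a_+^2r^2)\,.
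\]

Since $1/(\lambda\omega)\le\tau$, a bound $O^*_n$ implies the same bound at the scales $(\tilde v,\ell/\lambda,1/(\lambda\omega))$. There we may replace $\tilde v$ by $v$, by Lemma~\ref{L.compare} and because $\tilde v-v=O(ar)$. So $O^*_n(A)\subset O^+_n(A)$, and item (i) of Proposition~\ref{P.pert} follows.

By Lemma~\ref{L.compose}(i), $(\phi^{\rm s})^{\pm1}-\id=O(\ell r)$, and composition with $(\phi^{\rm s})^{-1}$ preserves $O_n(A)$. Together with \eqref{E.fastcomp}, this gives item (ii). It also gives $\nabla\phi^{-1}=O^*(\lambda)$, and $u\circ\phi^{-1}=O_n^*(r)$ for $u=O_n(r)$. Item (iii) follows because $\phi_*u=\adj(\nabla\phi^{-1})\,u\circ\phi^{-1}$, where $\adj$ is the adjugate matrix. Proposition~\ref{P.pert} is proved.

\section{Proof of Proposition \ref{P.step}}\label{S.step}

Let $L$ be as in Proposition~\ref{P.pert}. Choose integers $k_0\le N$, depending only on $\delta$, with
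\begin{equation}\label{E.N}
\epsilon^{k_0}\le a^5\,,\qquad \epsilon^N\le a^{L+k_0+5}\,.
\end{equation}
In this section $O$ refers to the scales $(v,\ell,1/\omega)$, with $\ell:=a/\omega$.

\subsection{Mollification}

Let $\mu:=\epsilon\ell r$ and $\Psi_y(x):=x+\mu(x)y$ for $|y|\le1$. For a smooth function $\eta$ supported in the unit ball, put $J_\eta f:=\int f\circ\Psi_y\,\eta(y)\,dy$. By Lemma~\ref{L.compose}(ii), $J_\eta$ preserves $O_n(A)$ for $n\le N+1$. Moving derivatives onto the kernel gives
\[
\mu\,\partial_iJ_\eta f=-J_{\partial_i\eta}f-\partial_i\mu\,J_{\Div(y\eta)}f\,.
\]
Hence $\nabla^kJ_\eta f=O_N(A\mu^{-k})$ for every $k$ if $f=O_N(A)$.

Fix $\eta$ with integral $1$ and vanishing moments of orders $1,\dots,N$. Define
\[
\bar R:=J_\eta R\,,\qquad \bar v:=\int\adj(\nabla\Psi_y)\,v\circ\Psi_y\,\eta(y)\,dy\,.
\]
The field $\bar v$ is solenoidal by Piola's identity. Explicitly,
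\[
\adj\nabla\Psi_y=(1+y\cdot\nabla\mu)\,\Id-y\otimes\nabla\mu\,.
\]
Since $v\circ\Psi_y-v=\mu\int_0^1(\nabla v\circ\Psi_{ty})\,y\,dt$, the difference $\bar v-v$ is $O_N(ar)$. It is also $O_{N+1}(r)$. By Lemma~\ref{L.compare}, $v$ and $\bar v$ define the same classes up to order $N+1$. Letting the first derivative fall on the integrand and the others on the kernel, we get
\begin{equation}\label{E.high}
\nabla^k\nabla\bar v=O_N(\omega\mu^{-k})\,,\qquad \nabla^k\bar R=O_N(a^2r^2\mu^{-k})\qquad\text{for all }k\geq0\,.
\end{equation}

For $k+m\le N$, we have $|\nabla_y^m\nabla_x^k[\adj(\nabla\Psi_y)\,v\circ\Psi_y]|\le C\epsilon^m(\ell r)^{-k}r$. The same bound holds for $R\circ\Psi_y$, with $r^2$ in place of the last factor. Taylor expansion in $y$ to order $N-k$ gives
\begin{equation}\label{E.close}
|\nabla^k(\bar v-v)|\le C\epsilon^N\mu^{-k}r\,,\qquad |\nabla^k(\bar R-R)|\le C\epsilon^N\mu^{-k}r^2\qquad(k\le N)\,.
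\end{equation}

\subsection{Recovering the derivatives}

Let $\bar\omega:=\omega/\epsilon$, and let $\bar O$ refer to the scales $(\bar v,a/\bar\omega,1/\bar\omega)$. We will use two descriptions of the new letters. On the one hand, they are $\epsilon$ times the letters of $(\bar v,\ell,1/\omega)$. On the other hand, they are $\mu\partial_i$ and $a^{-1}(\bar v/r)\cdot\mu\nabla$. We claim that
\begin{align}
\nabla\bar v&=\bar O_{N+1+L}(\omega)\,,& \bar R&=\bar O_{N+1+L}(a^2r^2)\,,\label{E.bar1}\\
v-\bar v&=\bar O_{N+1}(a^5r)\,,& R-\bar R&=\bar O_N(a^5r^2)\,.\label{E.bar2}
\end{align}

In \eqref{E.bar1}, words of length at most $N$ are covered by \eqref{E.high} with $k=0$. Write a longer word as $W'W''$, with $W'$ of length $N$. By the second description and \eqref{E.high}, $W''\nabla\bar v=O_N(a^{-L-1}\omega)$. By the first description, $W'$ then gains a factor $\epsilon^N\le a^{L+1}$. The argument for $\bar R$ is the same.

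In \eqref{E.bar2}, words of length at least $k_0$ gain a factor $\epsilon^{k_0}\le a^5$, by the first description. For shorter words, the second description and \eqref{E.close} give a factor $a^{-k_0}\epsilon^N\le a^5$. This proves the claim.

\subsection{Conclusion}

By \eqref{E.bar1}, we can apply Proposition~\ref{P.pert} to $(\bar v,\bar R)$, with $\bar\omega$ in place of $\omega$ and $n=N+1$. We use the resulting map $\phi$ to push forward the original field, and set $v_+:=\phi_*v$. By item (iii), \eqref{E.bar2} and $\lambda\le1/a$,
\[
v_+=\phi_*\bar v+O_{N+1}^+(a^3r)=\bar v+O^+_{N+1}(ar)\,.
\]
Hence $|v_+-v|\le Car$ and $\nabla v_+=O_N^+(\lambda\bar\omega)=O_N^+(\epsilon\omega_+)$. By item (i), \eqref{E.bar2} and the relation $v\otimes v\equiv R$,
\[
v_+\otimes v_+\equiv\bar v\otimes\bar v-\bar R+O_N^+(\epsilon a_+^2r^2)\equiv R_+\,,\qquad R_+=O_N^+(\epsilon a_+^2r^2)\,.
\]
By Lemma~\ref{L.compare}, we may replace $\bar v$ by $v_+$ in the scales of $O^+$. The letters of $(v_+,a_+/\omega_+,1/\omega_+)$ are smaller constant multiples of the resulting ones. At these scales, therefore, $\|\nabla v_+\|_N\le C\epsilon\omega_+$ and $\|R_+/r^2\|_N\le C\epsilon a_+^2$. Item (ii) gives $|\phi^{\pm1}-\id|\le C\epsilon a/\omega$ and $|\nabla\phi^{\pm1}|\le C\epsilon^2(a/a_+)^{2+\delta}$. The proposition follows on taking $a_*$ so small that $C\epsilon\le1$.

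\section{Proof of Proposition \ref{P.initial}}\label{S.initial}

We must generate the stress $S:=r^2\,\Id-v_0\otimes v_0$. It is not small, but $Sv_0=0$, and for this reason no slow diffeomorphism is needed.

Apply Sections~\ref{SS.boxes} and~\ref{SS.slabs} with $v=v_0$, $\omega=1$, $\ell$ small and $\tau:=\ell^{3/2}$. Then $\nu\le4\ell^{1/2}$. The rescaled fields $v_0(x_j+\rho\,\cdot)/\rho$ are bounded in every $C^k$ on the unit ball, so $|\nabla^kP|\le C_kr^{1-k}$ uniformly in $j$ and $\ell$. In a change of coordinates, $s'-s$ and $z'$ depend only on $z$. Their first derivatives are bounded, and those of order $k\ge2$ are at most $C_k\ell^k/\tau\le C_k$. Hence $\Sigma$ and $\chi_j$ are bounded in every $C^k(s,z)$, uniformly in $j$ and $\ell$.

We use only the slabs with $i=1,2$, and now set
\[
\theta_I:=P_i\,,\qquad \vartheta_I:=P_0\,,\qquad \zeta_I=\zeta_{ji}:=\nabla P_i\times\nabla P_0\,,\qquad \gamma_I:=c_I[\rho^2]^{1/2}\,.
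\]
On $Q_j$ we have $S=\rho^2\sum_{i}\zeta_{ji}\otimes\zeta_{ji}+O_0(\ell r^2)$. Let $T:=\sum_Ig_I^2\gamma_I^2\zeta_I\otimes\zeta_I$ and $G_{ji}:=G_{ji}[\rho^2]$. By \eqref{E.moment},
\begin{equation}\label{E.ST}
\begin{aligned}
S-T&=\sum_{j,i}\partial_s^2G_{ji}\,\zeta_{ji}\otimes\zeta_{ji}+O_0(\ell r^2)\\
&=\inc\Big(\sum_{j,i}\tau^2\rho^2G_{ji}\nabla P_i\otimes\nabla P_i\Big)+O_0(\ell^{1/2}r^2)\,.
\end{aligned}
\end{equation}
Indeed, every term of $\inc$ other than the one with $\partial_s^2G_{ji}$ carries a factor of at most $C\tau/\ell$. In particular, $T\to S$ in the sense of distributions as $\ell\to0$.

Now fix $\ell$ and let $\lambda$ be a free large parameter. Define $\psi$ in each slab by \eqref{E.wave}, and let $\phi:=e^{\curl\psi}$. Since $\vartheta=P_0$, the right-hand side of \eqref{E.bracket} vanishes. Thus \eqref{E.w} gives $v:=\phi_*v_0=v_0+w$, with
\[
w=\curl(gF\nabla P_0)=\sqrt2\,g\gamma\,\zeta\cos\varphi+O_0(r/\lambda)\,.
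\]
Here and in the next display, the implicit constants may depend on $\ell$. For large $\lambda$, we have $|v|\le C_0r$ and $|\phi-\id|\le C_0\tau$, with $C_0$ independent of $\ell$. In the slabs $v\cdot\nabla P_0=\rho$, so $|v|\ge r/2$ everywhere.

At the scales $(v_0,\ell/\lambda,\tau)$, the potential $gF\nabla P_0$ is $O_n(r^2/\lambda)$ for every $n$. Lemma~\ref{L.div}(i) and the computation \eqref{E.osc} give
\[
\Div(v_0\odot w+w\otimes w)=\Div\big(T+O_0(r^2\lambda^{-1}\log\lambda)\big)\,.
\]
Since $v_0\otimes v_0+S=r^2\,\Id$, it follows from \eqref{E.ST} that $\Div(v\otimes v)-\nabla r^2=\Div R$. For large $\lambda$ we have $|R|\le C\ell^{1/2}r^2$, with $C$ independent of $\ell$.

As $\lambda\to\infty$, $w\to0$ in $H^{-1}$. By the Riemann--Lebesgue lemma, $|v|^2v$ converges weakly to $(r^2+\operatorname{tr}T)v_0+2Tv_0$. As $\ell\to0$, this tends weakly to $(r^2+\operatorname{tr}S)v_0+2Sv_0=3r^2v_0$. All these fields are uniformly bounded, so a diagonal sequence has the required properties.

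\section{Proof of Theorem \ref{T.main}}\label{S.proof}

\subsection{The iteration}

Take a real number $m>3$ slightly smaller than $1/\alpha$, so that $m(1-\beta)>2$ and $m(1-\beta')>2\beta'$. Then take $\delta\le\frac14$ so small that $2+\delta\le m-1$ and
\begin{equation}\label{E.exp}
\begin{gathered}
1-\alpha>\alpha(1+\delta)(m-1)\,,\\
m(1-\beta)>(1+\delta)(2+\delta)\,,\qquad m(1-\beta')>\beta'(1+\delta)(2+\delta)\,.
\end{gathered}
\end{equation}
Let $N,a_*,C$ be given by Proposition~\ref{P.step} with $C_1:=2C_0$. Put $a_{q+1}:=a_q^{1+\delta}$, where $a_1\le a_*$ is so small that $\sum a_q\le2a_1$ and $2(C+1)a_1<\min\{\frac14,\frac{\varepsilon_0}2\}$.

Let $(\Phi_1,v_1,R_1):=(\phi^k,v^k,R^k)$ be given by Proposition~\ref{P.initial}. We take $k$ so large that $|R_1|\le a_1^2r^2$ and $\|\Phi_1-\id\|_{C^0}+\|v_1-v_0\|_{H^{-1}}<\varepsilon_0/2$. Both $\nabla v_1$ and $R_1/r^2$ are in $\cT^0$. Hence $(v_1,R_1)$ has level $(a_1,\omega_1)$ and order $N$ if $\omega_1$ is large. Set $\omega_q:=\omega_1(a_1/a_q)^{m-1}$. Then $\omega_{q+1}\ge(a_q/a_{q+1})^{2+\delta}\omega_q$.

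Proposition~\ref{P.step} now yields tame diffeomorphisms $\Phi_{q+1}=\phi_q\circ\Phi_q$ and subsolutions $(v_q,R_q)$ of level $(a_q,\omega_q)$, with $v_q=(\Phi_q)_*v_0$. It applies at every step, because $|v_q-v_1|\le2Ca_1r$ implies
\begin{equation}\label{E.size}
\tfrac14r\le|v_q|\le2C_0r\,.
\end{equation}
With implicit constants independent of $q$, we have
\begin{align*}
\|v_{q+1}-v_q\|_{C^0}&\lesssim a_q\,,& \|\nabla v_q\|_{L^\infty}&\lesssim a_q^{1-m}\,,\\
\|\Phi_{q+1}-\Phi_q\|_{C^0}&\lesssim a_q^m\,,& \|\nabla\Phi_q^{\pm1}\|_{L^\infty}&\lesssim a_q^{-2-\delta}\,,
\end{align*}
and hence $\|\Phi_{q+1}^{-1}-\Phi_q^{-1}\|_{C^0}\lesssim a_q^{m-2-\delta}$. By interpolation and \eqref{E.exp}, the increments of $v_q$, $\Phi_q$ and $\Phi_q^{-1}$ are bounded by positive powers of $a_q$ in $C^\alpha$, $C^{\beta'}$ and $C^\beta$, respectively.

These sequences therefore converge to a field $v$, a volume-preserving homeomorphism $\Phi$, and its inverse. Since $R_q\to0$ uniformly, $v$ is a steady Euler flow. Items (iii) and (v) follow from the choice of $a_1$ and $k$ and from \eqref{E.size}.

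The maps $\Phi_q$ need not be smooth at $\partial\Omega$. To obtain (i) and (ii), fix $q$ and multiply each of the finitely many potentials that define $\Phi_q$ by $1-\kappa(nr)$. The new potentials are smooth on $\TT^3$ and bounded in $\cT^2$ uniformly in $n$. They define smooth volume-preserving diffeomorphisms $\Phi_{q,n}$. The maps $\Phi_{q,n}^{\pm1}$ and the fields $(\Phi_{q,n})_*v_0$ are Lipschitz uniformly in $n$. They agree with $\Phi_q^{\pm1}$ and $v_q$ outside a set $\{0<r<C_q/n\}$. So they converge to them in every H\"older norm of exponent less than $1$, and we may replace $\Phi_q$ by a diagonal sequence.

\subsection{Uniqueness of the flow}

The flows $\Phi_q\circ X_t^0\circ\Phi_q^{-1}$ of $v_q$ converge uniformly to $X_t$. Passing to the limit in the integral form of the ODE shows that $X_t$ is a flow of $v$. It is $\beta$-regular because $\Phi^{-1}\in C^\beta$.

\begin{lemma}\label{L.transport}
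Let $\alpha,\beta,\sigma\in[0,1)$ with $\alpha+\beta+\sigma>1$. Let $v\in C^\alpha$ be solenoidal, with a flow $X_t=\Phi\circ X^0_t\circ\Phi^{-1}$ such that $X^0_t$ is smooth and $\Phi^{-1}\in C^\beta$. Then every continuous weak solution $u\in L^\infty_{\rm loc}(\RR,C^\sigma)$ of $\partial_tu+\Div(uv)=0$ satisfies $u(t)\circ X_t=u(0)$.
\end{lemma}

\begin{proof}
If $Y_t$ is any flow of $v$ and $g$ is continuous, then $g\circ Y_{-t}$ is a weak solution. To see this, differentiate the identity $\int(g\circ Y_{-t})f=\int g\,(f\circ Y_t)$ for smooth $f$. In particular, for smooth $f$,
\[
u'(t):=f\circ\Phi^{-1}\circ X_{-t}=f\circ X^0_{-t}\circ\Phi^{-1}
\]
is a solution in $L^\infty_{\rm loc}(\RR,C^\beta)$. Let a subscript $\ell$ denote a standard mollification in space. Since $\Div v_\ell=0$,
\[
\frac d{dt}\int u_\ell u'_\ell=\int[(uv)_\ell-u_\ell v_\ell]\cdot\nabla u'_\ell+\int[(u'v)_\ell-u'_\ell v_\ell]\cdot\nabla u_\ell\,.
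\]
By the commutator estimate of \cite{CET}, the two brackets are bounded by $C\ell^{\alpha+\sigma}$ and $C\ell^{\alpha+\beta}$. So the right-hand side is at most $C\ell^{\alpha+\beta+\sigma-1}$ in absolute value, and $\int uu'$ is constant. As $X_t$ preserves volume,
\[
\int\big(u(t)\circ X_t-u(0)\big)\,f\circ\Phi^{-1}=0\,.
\]
The functions $f\circ\Phi^{-1}$ are dense in $C^0$, and the lemma follows.
\end{proof}

Let $Y_t$ be a $\sigma$-regular flow of $v$ with $\sigma>1-\alpha-\beta$. Applying the lemma to $u=g\circ Y_{-t}$, we get $g\circ Y_{-t}\circ X_t=g$ for a family of functions $g$ that separates points. Hence $Y_t=X_t$. Since $\beta>1-\alpha-\beta$, this proves (iv).

\subsection{Failure of Bernoulli's law}

If $v_0\cdot\nabla r^2\not\equiv0$, fix a smooth $f$ with $\int r^2v_0\cdot\nabla f\ne0$. The pressure of $v$ satisfies
\[
\nabla(p+r^2)=-\Div(v\otimes v-v_1\otimes v_1+R_1)\,.
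\]
After adding a constant to $p$, we get $\|p+r^2\|_{L^2}+\|v-v_1\|_{C^0}\le C'a_1$, with $C'$ independent of $a_1$ and $k$. Thus $\int Bv\cdot\nabla f$ differs by at most a fixed multiple of $a_1$ from
\[
\int\big(\tfrac12|v^k|^2-r^2\big)v^k\cdot\nabla f\,.
\]
By Proposition~\ref{P.initial}, this tends to $\frac12\int r^2v_0\cdot\nabla f$. Taking $a_1$ small and then $k$ large gives (vi). Theorem~\ref{T.main} is proved.

\section{Proof of Theorem \ref{T.rigid}}\label{S.rigid}

Anosov \cite{An} proved that every compact connected smooth manifold of dimension at least three carries a $C^\infty$ flow that preserves a given smooth volume and is ergodic with respect to it. Let $u$ generate such a flow on $\mathbb S^3=\RR^3\cup\{\infty\}$. Almost every orbit of $u$ is dense and avoids~$\infty$.

Let $\mathbb B:=\{|x|<\frac14\}\subset\TT^3$. Define $\Pi:\TT^3\to\mathbb S^3$ by $\Pi(x):=e^{1/(1-16|x|^2)}x$ on $\mathbb B$ and $\Pi:=\infty$ elsewhere. This map is smooth, as one sees in the chart $y/|y|^2$ at infinity. It restricts to a diffeomorphism $\mathbb B\to\RR^3$. Define $v_0$ by
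\[
\iota_{v_0}(dx_1\wedge dx_2\wedge dx_3):=\Pi^*(\iota_u\mathrm{vol}_{\mathbb S^3})\,.
\]
The form on the right is closed, so $v_0$ is smooth and solenoidal. It vanishes outside $\mathbb B$. In $\mathbb B$ it is a multiple of $\Pi^*u$ by a nowhere vanishing function. Hence $v_0$ has an orbit that is dense in~$\mathbb B$.

Suppose that $X_t:=\Phi\circ X_t^0\circ\Phi^{-1}$ is a flow of a steady Euler flow $v\in C^\alpha$, with $\alpha>\frac13$. By Schauder estimates, $p$ and $B$ are in $C^\alpha$. Mollifying \eqref{E.Euler} and setting $T_\ell:=(v\otimes v)_\ell-v_\ell\otimes v_\ell$, we find
\[
\Div\big[(p_\ell+\tfrac12|v_\ell|^2)v_\ell+T_\ell v_\ell\big]=T_\ell:\nabla v_\ell\,.
\]
As in \cite{CET}, the right-hand side is bounded by $C\ell^{3\alpha-1}$. So \eqref{E.Bernoulli} holds, that is, $B$ is a time-independent solution of the continuity equation.

We claim that $B\circ X_t=B$. Under condition (i), this is Lemma~\ref{L.transport} with $\sigma=\alpha$. Under condition (ii), we use the superposition principle \cite[Theorem~8.2.1]{AGS}. It states that a weakly continuous curve of probability measures solving the continuity equation of a bounded field is the family of time marginals of a measure on the integral curves. We apply it to a normalized multiple of $(B+c)\,dx$, with $c$ large. Since the integral curves are unique, this measure is invariant under $X_t$. So is $dx$, and the claim follows.

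By the existence of a dense orbit, $B$ is constant on $K:=\Phi(\overline{\mathbb B})$. On the connected open set $\TT^3\setminus K$ we have $X_t=\id$, so $v=0$ and $B=p$ is constant there too. By continuity, $B$ is constant on $\TT^3$. Therefore
\begin{equation}\label{E.Beltrami}
\Div\big(v\otimes v-\tfrac12|v|^2\,\Id\big)=0\,.
\end{equation}
The set $K$ has the simply connected open neighborhood $\Phi(\{|x|<\frac13\})$, which lifts to $\RR^3$. Cutting off this lift, we obtain a smooth field $\xi$ on $\TT^3$ with $\nabla\xi=\Id$ on $K$. Testing \eqref{E.Beltrami} with $\xi$ gives $\int(|v|^2-\frac32|v|^2)=0$. Thus $v=0$ and $X_t^0=\id$ for all $t$, which is a contradiction.

\appendix
\section{Some auxiliary results}

The first lemma applies to any two finite systems of letters $\{Z\}$ and $\{Z'\}$, with associated classes $O$ and $O'$.

\begin{lemma}\label{L.compare}
Let $\Psi$ be a smooth map such that $Z'(f\circ\Psi)=\sum_Zc_{Z'Z}\,(Zf)\circ\Psi$ for all $f$, with $c_{Z'Z}=O'_{n-1}(1)$. Then $f=O_n(1)$ implies $f\circ\Psi=O'_n(1)$. If $\Psi=\id$, one may assume instead that $c_{Z'Z}=O_{n-1}(1)$. In particular, the classes $O_n$ of the scales $(v,\ell,\tau)$ do not change if one adds to $v$ a field that is $O_{n-1}(\ell r/\tau)$.
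\end{lemma}

\begin{proof}
The first two claims follow from the Leibniz rule by induction on $n$. For the third, the second claim gives one inclusion. The added field then satisfies the same bound at the new scales, which gives the other inclusion.
\end{proof}

\begin{lemma}\label{L.compose}
Assume \eqref{E.H} to order $n$.
\begin{enumerate}
\item If $\xi=O_{n+1}(\ell r)$ and $|t|\le1$, then $e^{t\xi}_*$ preserves $O_n(A)$ for tensors of any type. This includes tensors defined on open subsets of $\Omega$.
\item If $|y|\le\frac12$, composition with $\id+\ell ry$ preserves $O_k(A)$ for $k\le n+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $T_t:=e^{t\xi}_*T$. Then $(\partial_t+\xi\cdot\nabla)T_t$ is linear in $T_t$, with coefficients given by $\nabla\xi=O_n(1)$. The commutators
\begin{align*}
[\ell r\partial_i,\xi\cdot\nabla]&=\ell r\,\partial_i\xi\cdot\nabla-\ell(\xi\cdot\nabla r)\partial_i\,,\\
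[\tau D,\xi\cdot\nabla]&=\tau(D\xi-\xi\cdot\nabla v)\cdot\nabla
\end{align*}
are combinations of letters with coefficients $O_n(1)$. So along each orbit of $\xi$, the functions $WT_t$, for words of length at most $n$, solve a linear system with bounded coefficients. Along the orbit, $r$ changes by a bounded factor. Gr\"onwall's inequality gives the claim.

(ii) Let $u:=\ell ry$ and $\Psi:=\id+u$. Then
\begin{align*}
\ell r\partial_i(f\circ\Psi)&=\frac r{r\circ\Psi}\,(\partial_i\Psi)\cdot(\ell r\nabla f)\circ\Psi\,,\\
\tau D(f\circ\Psi)&=(\tau Df)\circ\Psi+\frac{\tau(v-v\circ\Psi+Du)}{\ell\,r\circ\Psi}\cdot(\ell r\nabla f)\circ\Psi\,.
\end{align*}
The case $k=0$ holds because $\frac12r\le r\circ\Psi\le\frac32r$. Assume the claim to order $k-1$ for all $y$. Then $r\circ\Psi=O_{k-1}(r)$ and
\[
v\circ\Psi-v=\int_0^1\nabla v\circ(\id+tu)\,u\,dt=O_{k-1}(\omega\ell r)\,.
\]
All the coefficients above are thus $O_{k-1}(1)$, and Lemma~\ref{L.compare} applies. The same formulas with $f=r$ give $r\circ\Psi=O_k(r)$, which takes care of the weight.
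\end{proof}

The last lemma puts the linear terms in divergence form. It uses the convention on orders from Section~\ref{S.overview}.

\begin{lemma}\label{L.div}
Assume \eqref{E.H}. Let $A=cr^2$ and $\Lambda:=1+\log\frac1{\omega\ell}$.
\begin{enumerate}
\item There is a linear operator $\mathcal R$ from potentials in $\cT^2$ to symmetric matrices in $\cT^2$ such that $\Div\mathcal R\Theta=\Div(v\odot\curl\Theta)$. If $\Theta=O(A)$, then $\mathcal R\Theta=O(\Lambda A/\tau)$.
\item For each symmetric $H\in\cT^2$ there are $\psi\in\cT^2$ and a symmetric $E\in\cT^2$, both linear in $H$, such that
\[
v\odot\curl\cL_v\psi\equiv D^2H+E\,.
\]
If $H=O(A)$, then $\psi=O(\Lambda A)$ and $E=O(\Lambda^2\omega A/\tau)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both statements are linear. Using a dyadic partition of unity in $r$, we may assume that $\Theta$ and $H$ are supported in $\{r_0/2\le r\le2r_0\}$, with $r_0\le1$. The outputs will be supported in $\{r_0/4<r<4r_0\}$, with bounds uniform in $r_0$, so they can be summed. On this set we replace $r$ by $r_0$ in the weights and in the letters. All the letters are then solenoidal. Put $b:=r_0/(100\omega)$.

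\emph{Step 1: convolutions.} Let $K$ be smooth away from $0$ and supported in $|x|\le2b$, with $\int|x|^m|\nabla^mK|\le C_m\mathsf M$ for all $m\ge0$. We claim that, for $f=O(1)$ supported in $\{r_0/3\le r\le3r_0\}$,
\begin{equation}\label{E.kernel}
K*f=O(\mathsf M)\,,\qquad D(K*f)-K*Df=O(\omega\mathsf M)\,.
\end{equation}
By cutting off $K$ near $0$ and passing to the limit, we may assume that $K$ is smooth. For any letter $Z$ and smooth kernel $k$, integration by parts gives
\[
Z\int k(x,y)f(y)\,dy=\int k\,Zf\,dy+\int\big[(Z_x+Z_y)k\big]f\,dy\,.
\]
A nonempty word in the operators $Z_x+Z_y$ maps $K(x-y)$ to a sum of terms
\[
\nabla^mK(x-y)\big[V_1(x)-V_1(y),\dots,V_m(x)-V_m(y)\big]\,,\qquad m\ge1\,,
\]
where each $V_i$ is a word applied to $\tau v$. From $\nabla Df=D\nabla f+\nabla f\,\nabla v$ and \eqref{E.H}, we get $|\nabla V_i|\le C\omega\tau$. So each term has integral at most $C\omega\tau\mathsf M$ in absolute value. This proves \eqref{E.kernel}.

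\emph{Step 2: a truncated Newtonian potential.} Let $\Gamma(x):=-\kappa(|x|/b)/(4\pi|x|)$ and $\cG f:=\Gamma*f$. Then $\Delta\cG=1-\cS$, where $\cS$ is the convolution with a fixed smooth kernel rescaled to length $b$. By \eqref{E.kernel},
\begin{equation}\label{E.S}
\cS f=O(1)\,,\qquad \cS\nabla f=O(\omega/r_0)\,.
\end{equation}
Split $\Gamma=\Gamma_1+\Gamma_2$ with $\Gamma_1:=\kappa(|x|/(\ell r_0))\,\Gamma$, and write $\nabla^2\cG f=\Gamma_1*\nabla^2f+\nabla^2\Gamma_2*f$. Step 1 applies to $\Gamma_1$ with $\mathsf M=(\ell r_0)^2$, and to $\nabla^2\Gamma_2$ with $\mathsf M=\Lambda$. Also $[D,\nabla^2]f=O(\omega(\ell r_0)^{-2})$. Hence
\begin{equation}\label{E.CZ}
\nabla^2\cG f=O(\Lambda)\,,\qquad [D,\nabla^2\cG]f=O(\Lambda\omega)\,.
\end{equation}
Suppose that $T$ is symmetric and $\Div T=\Div M$, where $M$ need not be symmetric. With $u:=\cG\Div M$ we have $\Delta u=(1-\cS)\Div T$, that is,
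\begin{equation}\label{E.sym}
\Div T=\Div\big(\cS T+\nabla u+(\nabla u)^T-(\Div u)\,\Id\big)\,.
\end{equation}
The matrix on the right is symmetric. By \eqref{E.CZ}, $\nabla u$ has the size of $M$ times $\Lambda$.

\emph{Step 3: proof of (i).} Let $w:=\curl\Theta$. We have $\Div(v\odot w)=[v,w]+2w\cdot\nabla v$, with $[v,w]=\curl\cL_v\Theta$ and $w\cdot\nabla v_i=\Div(\Theta\times\nabla v_i)$. We also have $v_i\partial_k\Theta_l=\partial_k(v_i\Theta_l)-\Theta_l\partial_kv_i$. Together with \eqref{E.S}, these identities give
\begin{equation}\label{E.lin}
\Div(v\odot w)=\curl D\Theta+\Div O(\omega A)\,,\qquad \cS(v\odot w)=O(\omega A)\,.
\end{equation}
The curl of a field is the divergence of an antisymmetric matrix of the same size. So (i) follows from \eqref{E.sym} with $T=v\odot w$ and $M=O(A/\tau)$.

\emph{Step 4: proof of (ii).} Let $\mathcal K:=-\cG\curl\Div$, and set $\psi:=\mathcal KH$, $\Theta:=\cL_v\psi$ and $w:=\curl\Theta$. We have $[D^2,\mathcal K]=D[D,\mathcal K]+[D,\mathcal K]D$. By \eqref{E.CZ},
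\[
\psi=O(\Lambda A)\,,\qquad \Theta=O(\Lambda A/\tau)\,,\qquad D\Theta=\mathcal KD^2H+O(\Lambda\omega A/\tau)\,.
\]
Since $-\curl\curl=\Delta-\nabla\Div$,
\[
\curl\mathcal KD^2H=\Div(1-\cS)D^2H-\nabla\pi\,,\qquad \pi:=\cG\Div\Div D^2H\,.
\]
Put $T':=v\odot w-(1-\cS)D^2H$. By \eqref{E.lin}, $\Div(T'+\pi\,\Id)=\Div M$ with $M=O(\Lambda\omega A/\tau)$. Moreover, by \eqref{E.S},
\[
\cS D^2H=\cS\,\partial_k(v_kDH)=O(\omega A/\tau)\,.
\]
With \eqref{E.lin}, this gives $\cS T'=O(\Lambda\omega A/\tau)$. Applying \eqref{E.sym} to $T'+\pi\,\Id$ yields $T'\equiv O(\Lambda^2\omega A/\tau)$. Since $v\odot w-D^2H=T'-\cS D^2H$, the proof is complete.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGS} L. Ambrosio, N. Gigli, G. Savar\'e, \emph{Gradient flows in metric spaces and in the space of probability measures}, 2nd ed., Birkh\"auser, Basel, 2008.

\bibitem{An} D.V. Anosov, Existence of smooth ergodic flows on smooth manifolds, Math. USSR-Izv. 8 (1974) 525--552.

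\bibitem{AK} V.I. Arnold, B.A. Khesin, \emph{Topological methods in hydrodynamics}, Springer, New York, 1998.

\bibitem{CC} D. Chae, P. Constantin, Remarks on a Liouville-type theorem for Beltrami flows, arXiv:1407.7303.

\bibitem{CS} A. Choffrut, L. Sz\'ekelyhidi Jr., Weak solutions to the stationary incompressible Euler equations, SIAM J. Math. Anal. 46 (2014) 4060--4074.

\bibitem{CV} K. Cieliebak, E. Volkov, A note on the stationary Euler equations of hydrodynamics, Ergodic Theory Dynam. Systems 37 (2017) 454--480.

\bibitem{CET} P. Constantin, W. E, E.S. Titi, Onsager's conjecture on the energy conservation for solutions of Euler's equation, Comm. Math. Phys. 165 (1994) 207--209.

\bibitem{DS} C. De Lellis, L. Sz\'ekelyhidi Jr., Dissipative continuous Euler flows, Invent. Math. 193 (2013) 377--407.

\bibitem{EPP} A. Enciso, J. Pe\~nafiel-Tom\'as, D. Peralta-Salas, Steady 3d Euler flows via a topology-preserving convex integration scheme, arXiv:2501.13632.

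\bibitem{EPP2} A. Enciso, J. Pe\~nafiel-Tom\'as, D. Peralta-Salas, H\"older continuous dissipative solutions of ideal MHD with nonzero helicity, arXiv:2507.23749.

\bibitem{EP} A. Enciso, D. Peralta-Salas, Obstructions to topological relaxation for generic magnetic fields, Arch. Ration. Mech. Anal. 249 (2025).

\bibitem{GS1} M. Giardi, L. Sz\'ekelyhidi Jr., $C^{1/5^-}$ convex integration solutions of ideal MHD, arXiv:2604.12091.

\bibitem{GS2} M. Giardi, L. Sz\'ekelyhidi Jr., Onsager's conjecture for ideal magnetohydrodynamics, arXiv:2609.19506.

\bibitem{GR} V. Giri, R.-O. Radu, The Onsager conjecture in 2D: a Newton--Nash iteration, Invent. Math. 238 (2024) 691--768.

\bibitem{GLT} J. G\'omez-Serrano, L. Liehr, M.A. Taylor, Counterexamples to Grad's conjecture, arXiv:2609.24739.

\bibitem{Isett} P. Isett, A proof of Onsager's conjecture, Ann. of Math. 188 (2018) 871--963.

\bibitem{Ka} A. K\"all\'en, Isometric embedding of a smooth compact manifold with a metric of low regularity, Ark. Mat. 16 (1978) 29--50.

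\bibitem{Mo} H.K. Moffatt, Magnetostatic equilibria and analogous Euler flows of arbitrarily complex topology. Part 1, J. Fluid Mech. 159 (1985) 359--378.

\bibitem{Na} N. Nadirashvili, Liouville theorem for Beltrami flow, Geom. Funct. Anal. 24 (2014) 916--921.

\end{thebibliography}

\end{document}
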